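\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{LT}{Lefschetz Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\K{\mathcal{K}}
\def\<{\langle}
\def\>{\rangle}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Trop}{Trop}

\begin{document}

\title{Homotopy groups of tropicalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the link of the tropicalization of any irreducible subvariety of a complex torus, of dimension $d$ and codimension $c$, is $\lfloor (d-2)/c\rfloor$-connected, and that this is optimal for all $d\geq 2$ and $c\geq 1$. The proof uses fiber products of the tropicalization map. For reducible varieties over arbitrary valued fields, and for nonrealizable tropical varieties, we obtain the corresponding optimal bounds from the Morse theory of the distance function.
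\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible subvariety of a torus, of dimension $d\geq2$. With respect to the trivial valuation, $\Trop(X)$ is the cone over a $(d-1)$-dimensional complex, its link, which is the logarithmic limit set of Bergman \cite{Bergman}. The one general theorem about the topology of this complex is that it is connected, and indeed connected through codimension one \cite{BJSST, CP}. It was once conjectured that it is always homotopy equivalent to a bouquet of $(d-1)$-spheres; see the introduction to \cite{Hacking}. This holds for hypersurfaces and for linear spaces. Hacking proved it for rational homology under smoothness and connectedness hypotheses on the initial degenerations of $X$, and Adiprasito and Bj\"orner proved Lefschetz theorems for smooth tropical varieties \cite{AB}. In general the conjecture is false. The higher connectivity theorems of Maclagan and Yu \cite{MY} and Lee \cite{Lee} need no smoothness, but they concern the number of facets that can be deleted without disconnecting the complex. As far as we know, no vanishing theorem for higher homotopy or homology groups has been available for arbitrary subvarieties of codimension greater than one.

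In this paper we determine how much of the bouquet conjecture survives. If $X$ has codimension $c$, in characteristic zero, then the link is
\[
\left\lfloor \frac{d-2}{c}\right\rfloor\text{-connected},
\]
and for every $d$ and $c$ the next homology group can be nonzero. Nothing is assumed about the singularities of $X$ or of its degenerations. For $c=1$ this is the bouquet theorem for hypersurfaces, and for $c\geq d-1$ it is the connectedness theorem. We also find the optimal bound for arbitrary balanced polyhedral complexes, and hence for reducible varieties over any valued field. It is smaller by at most one. We do not know whether irreducible varieties in positive characteristic satisfy the stronger bound.

The lifting theorem of \cite{Payne} presents $\Trop(X)$ as the image of $X$, and our approach is to recover the topology of this image from the fiber products of $X$ over it, to which Artin's vanishing theorem applies. The results are tropical counterparts of theorems on singular subvarieties of small codimension in projective space, due to Fulton and Hansen \cite{FH}, Faltings \cite{Faltings}, Huneke and Lyubeznik \cite{HL}, and Lyubeznik \cite{Lyubeznik}, which suggested the form of the bounds. A similar bound occurs in the work of Diederich and Forn{\ae}ss on $q$-convex functions \cite{DF}.

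\section{Preliminaries}

\subsection{Polyhedral sets}
A polyhedral set $V\subset\R^n$ is a finite union of closed convex polyhedra. Its star at $v\in V$ is the cone
\[
V_v=\{u\in\R^n \mid v+\epsilon u\in V \text{ for all small } \epsilon>0\},
\]
and its link at $v$ is the intersection of $V_v$ with the unit sphere. The link of a cone means its link at the origin. A space is $r$-connected if it is nonempty and $\pi_i$ is trivial for $0\leq i\leq r$.

We use Hoffman's inequality \cite{Hoffman}: if polyhedra $\sigma_1,\ldots,\sigma_r$ have a common point, then $\dist(x,\bigcap\sigma_i)$ is at most a constant times $\max_i\dist(x,\sigma_i)$. If they have no common point, then this maximum is bounded away from zero, by linear programming. Write $B_R=[-R,R]^n$.

\begin{lemma}\label{nbhd}
For small $\epsilon>0$, the inclusion of a polyhedral set $V$ in $V+B_\epsilon$ is a homotopy equivalence.
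\end{lemma}

\begin{proof}
Write $V=\bigcup\sigma_i$. For small $\epsilon$, a collection of the polyhedra $\sigma_i+B_\epsilon$ has a common point only if the corresponding $\sigma_i$ do. All intersections are convex, so the nerve theorem applies compatibly to both covers.
\end{proof}

\subsection{Tropicalization and its fibers}
Let $K$ be an algebraically closed field with a real valuation, possibly trivial, and let $T=\mathbb G_m^n$. Throughout, $X\subset T$ is a closed subvariety, not necessarily irreducible, of pure dimension $d\geq1$ and codimension $c=n-d\geq 1$. For $v\in\R^n$, let $X_v$ be the initial degeneration of $X$, formed after passing to an algebraically closed extension of $K$ with value group $\R$. Then $\Trop(X)$ is the set of $v$ for which $X_v$ is nonempty. By \cite{Payne}, the points of $X_v$ are exactly the residues of points of $X$ with valuation $v$, so we call $X_v$ the fiber over $v$. The following facts are standard; see \cite{BG, MS, Payne, Tevelev}.
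\begin{enumerate}
\item[(a)] $\Trop(X)$ is a polyhedral set of pure dimension $d$, unchanged by extension of the valued field. For the trivial valuation it is the support of a rational fan.
\item[(b)] The star of $\Trop(X)$ at $v$ is $\Trop(X_v)$, for the trivial valuation.
\item[(c)] Tropicalization commutes with products, and with closures of images under homomorphisms of tori.
\end{enumerate}

\subsection{Amoebas}
Suppose $K=\C$, with the trivial valuation. We identify complex varieties with their complex points. The map
\[
\Log:T\to\R^n,\qquad x\mapsto(-\log|x_1|,\ldots,-\log|x_n|)
\]
is proper, so the amoeba $\A=\Log(X)$ is closed. The next lemma is well known.

\begin{lemma}\label{amoeba}
If $R$ is large then $\A\subset\Trop(X)+B_R$ and $\Trop(X)\subset\A+B_R$.
\end{lemma}

\begin{proof}
We may assume $X$ is irreducible. By \cite{Tevelev}, there is a fan $\Sigma$ with support $\Trop(X)$ such that the closure $\overline X$ in the toric variety $Y_\Sigma$ is complete and the multiplication map $T\times\overline X\to Y_\Sigma$ is flat and surjective. Fix finitely many characters $\chi^u$ generating the coordinate ring of each affine chart $U_\sigma$.

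Since $\overline X$ is compact, it is covered by the sets $\{y\in U_\sigma \mid |\chi^u(y)|<C \text{ for all these } u\}$, for some $C$. Hoffman's inequality gives the first inclusion.

Flat maps are open, so the sets $\Log^{-1}(\operatorname{int}B_R)\cdot\overline X$ form an increasing open cover of $Y_\Sigma$. Each $\Log^{-1}(\sigma)$ lies in the compact subset of $U_\sigma$ where all $|\chi^u|\leq 1$, and hence in one member of this cover. This gives the second inclusion.
\end{proof}

\section{Concavity}

Our combinatorial results use only the following consequence of balancing, which Bieri and Groves call total concavity \cite{BG}.

\begin{definition}
A polyhedral set $V$ is concave at $v$ if every linear function that is nonpositive on $V_v$ vanishes on $V_v$. It is concave if it is concave at each of its points.
\end{definition}

\begin{lemma}[\cite{BG}]\label{trop concave}
$\Trop(X)$ is concave.
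\end{lemma}

\begin{proof}
The linear functions that are nonpositive on $\Trop(X_v)$ form a rational cone, so it is enough to consider an integral one, $u$. By (c), the closure of $\chi^u(X_v)$ in $\mathbb G_m$ has tropicalization $u(\Trop(X_v))\neq\R$. It is therefore finite, and its tropicalization is $\{0\}$.
\end{proof}

\begin{example}
The support of any pure balanced complex with positive weights is concave. Indeed, a general point of a star lies on a positively balanced one-dimensional fan contained in that star, obtained by intersecting with a general linear subspace through the point.
\end{example}

Stars of concave sets, finite unions of concave sets, and products of concave sets with vector spaces are clearly concave. We need two further properties.

\begin{lemma}\label{concave}
Let $V$ be a polyhedral set.
\begin{enumerate}
\item If $V$ is nonempty, concave, and of pure positive dimension, then it is unbounded.
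\item Let $H$ be an affine hyperplane through $v$. If $V$ is concave at $v$ and $V_v$ is invariant under translation along a line not parallel to $H$, then $V\cap H$ is concave at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\in V$ has maximal norm, then $\<v,\cdot\>$ is nonpositive on $V_v$, and so vanishes there. Moving in any nonzero direction of $V_v$ then increases the norm. This proves (1). In (2), $V_v$ is the product of $(V\cap H)_v$ with the line, and we extend linear functions by zero along the line.
\end{proof}

\section{Statement and applications of main results}

\begin{theorem}\label{main}
Suppose $K$ has characteristic zero and trivial valuation. If $X$ is irreducible, of dimension $d\geq2$ and codimension $c$, then the link of $\Trop(X)$ is $\lfloor (d-2)/c\rfloor$-connected.
\end{theorem}

\noindent In particular, the link is simply connected whenever $d\geq c+2$. Without irreducibility or realizability we have the following.

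\begin{theorem}\label{general}
Let $V\subset\R^n$ be a concave polyhedral set of pure dimension $d\geq1$ and codimension $c\geq1$, and let $m=\lceil d/c\rceil$.
\begin{enumerate}
\item The link of $V$ at any point is $(m-2)$-connected. So is its intersection with a general open hemisphere.
\item For every convex open set $U\subset\R^n$,
\[
H^i_c(V\cap U;\Z)=0 \ \text{ for } i<m,\quad\text{and}\quad H_j(U\smallsetminus V;\Z)=0\ \text{ for } j\geq n-m.
\]
\end{enumerate}
\end{theorem}

\noindent Examples in the Appendix show that neither theorem can be improved, for any $d$ and $c$. When $c=1$, part (2) reflects the convexity of the components of the complement of a tropical hypersurface. A different generalization of that fact, concerning the homology of the complement in degree $c-1$, was studied by Nisse and Sottile \cite{NS}.

By (b) and Lemma~\ref{trop concave}, the two theorems give the following statement over arbitrary valued fields.

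\begin{corollary}
For any $K$, the conclusions of Theorem~\ref{general} hold for $\Trop(X)$. If $d\geq 2$, the residue field has characteristic zero, and the fiber $X_v$ is irreducible, then the link of $\Trop(X)$ at $v$ is $\lfloor (d-2)/c\rfloor$-connected.
\end{corollary}

Tropical fans need not be Cohen--Macaulay, but their depth is at least the ratio of dimension to codimension.

\begin{corollary}
Let $\Sigma$ be a simplicial fan whose support is concave, of pure dimension $d$ and codimension $c$. Then the Stanley--Reisner ring of $\Sigma$, over any field, has depth at least $d/c$.
\end{corollary}

\begin{proof}
Let $L$ be the link of $\Sigma$. By \cite{Munkres}, the depth is at least $m$ if and only if $\widetilde H_i(L)$ and all $H_i(L,L\smallsetminus v)$ vanish for $i\leq m-2$. These are the reduced homology groups in degree $i$ of the links of $|\Sigma|$ at $0$ and at $v$.
\end{proof}

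\section{Distance functions of concave sets}

In this section we prove Theorem~\ref{general}. Let $1\leq c\leq N$, and let $W\subset\R^N$ be a nonempty concave set that is a finite union of polyhedra of codimension at most $c$. Put
\[
q=\lfloor N/c\rfloor .
\]
For $x\in\R^N$, let $\delta(x)$ be the Euclidean distance from $x$ to $W$, let $P(x)$ be the finite set of nearest points of $W$, and let
\[
D(x)=\conv\{x-p \mid p\in P(x)\}.
\]
This polytope serves as the gradient of $\delta^2/2$. The key observation is that it cannot contain a small general vector unless it has large dimension.

\begin{lemma}\label{key}
There are a finite union $E$ of proper linear subspaces of $\R^N$ and a constant $\kappa>0$ with the following property. If $D(x)$ contains a vector $a\notin E$ with $|a|<\kappa\,\delta(x)$, then $\dim D(x)\geq q$.
\end{lemma}

\begin{proof}
If $p\in P(x)$ then $\<x-p,\cdot\>$ is nonpositive on $W_p$. By concavity, $x-p$ lies in $W_p^\perp$. The subspaces $W_p^\perp$ have dimension at most $c$, and only finitely many occur as $p$ ranges over $W$. Let $E$ be the union of those sums of $q$ such subspaces that are not all of $\R^N$.

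Suppose $\dim D(x)<q$ and $a\in D(x)\smallsetminus E$. By Carath\'eodory's theorem, $a$ is a convex combination $\sum_{i=1}^q\lambda_i(x-p_i)$ with $p_i\in P(x)$. Since $a\notin E$, the sum of the $W_{p_i}^\perp$ is $\R^N$, and since $qc\leq N$, it is direct. Thus each $\lambda_i(x-p_i)$ is the image of $a$ under one of finitely many linear projections, and
\[
\delta(x)=\sum_i|\lambda_i(x-p_i)|\leq|a|/\kappa
\]
for a constant $\kappa>0$ depending only on $W$.
\end{proof}

\subsection{Morse theory}
We regularize $\delta^2/2$ in the usual way, setting
\[
g(y)=\max_{x}\left(\tfrac12\delta(x)^2-|x-y|^2\right).
\]
This function is semialgebraic. Since $\delta(x)\leq\delta(y)+|x-y|$, it satisfies $\delta^2/2\leq g\leq\delta^2$.

\begin{lemma}\label{regular}
The function $g$ is differentiable, with Lipschitz gradient. Every $y\in\R^N$ can be written uniquely as $x-a/2$ with $a\in D(x)$, and then
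\[
g(y)=\tfrac12\delta(x)^2-|x-y|^2\quad\text{and}\quad\nabla g(y)=a.
\]
\end{lemma}

\begin{proof}
The function $\varphi(x)=\frac12|x|^2-\frac12\delta(x)^2=\max_{p\in W}(\<p,x\>-\frac12|p|^2)$ is convex, with subdifferential $\partial\varphi(x)=\conv P(x)$. We have $g(y)=|y|^2-\widetilde\varphi(2y)$, where
\[
\widetilde\varphi(z)=\min_x\left(\varphi(x)+\tfrac12|x-z|^2\right).
\]
By Moreau's theorem \cite{Moreau}, this minimum is attained at the unique $x$ such that $z-x\in\partial\varphi(x)$, and $\widetilde\varphi$ has gradient $z-x$, which is Lipschitz in $z$. Take $z=2y$ and $a=2(x-y)$.
\end{proof}

Say that $W$ is \emph{regular at infinity} if there are no sequences $x_j\in\R^N$ and $a_j\in D(x_j)$ such that $|x_j|\to\infty$, $a_j\to0$, and $\delta(x_j)$ converges to a positive real number.

\begin{proposition}\label{morse}
With notation as above:
\begin{enumerate}
\item If $\Omega$ is a union of bounded components of $\R^N\smallsetminus W$, then $H_j(\Omega)=0$ for $j>N-q$, with any coefficients.
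\item If $W$ is regular at infinity, then it is $(q-2)$-connected.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (2), let $\Omega=\R^N\smallsetminus W$. Fix $\epsilon>0$ and $R>5\epsilon$, and consider the closed set $S=\Omega\cap\{\epsilon\leq g\leq R\}$. There is an $\eta>0$ such that $S_0=\{y\in S \mid |\nabla g(y)|\leq\eta\}$ is compact. This is clear in case (1), and follows from Lemma~\ref{regular} in case (2). Choose a smooth function $\chi$, compactly supported in $\Omega$ and equal to $1$ near $S_0$, and put
\[
h(y)=g(y)-\chi(y)\<a,y\>.
\]
If $a$ is small then $|h-g|<\epsilon$, and $|\nabla h|\geq\eta/2$ on $S\smallsetminus S_0$. The critical points of $h$ in $S$ are then the points $y\in S_0$ with $\nabla g(y)=a$.

Being semialgebraic, $g$ is smooth away from a closed set of measure zero. The image of this set under the Lipschitz map $\nabla g$ also has measure zero. By Sard's theorem, we may therefore choose $a$ so that $h$ is smooth near its critical points in $S$, and these are nondegenerate and hence finite in number. We may also require that $a\notin E$ and $|a|<\kappa\sqrt{2\epsilon}$.

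Let $y=x-a/2$ be one of these critical points, with $a\in D(x)$. Then $\delta(x)^2/2\geq g(y)\geq\epsilon$, so $\dim D(x)\geq q$, by Lemma~\ref{key}. On the polytope $x-\frac12D(x)$, which contains $y$, we have $g(y')=\frac12\delta(x)^2-|x-y'|^2$. Hence the Hessian of $h$ at $y$ is negative definite on the subspace parallel to this polytope. So every critical point of $h$ in $S$ has index at least $q$.

Choose $\alpha\in(2\epsilon,3\epsilon)$ and $\beta\in(R-2\epsilon,R-\epsilon)$ different from the values of $h$ at these points. The set $\Omega\cap\{\alpha\leq h\leq\beta\}$ lies in $S$. On it, $\nabla h$ is Lipschitz, and is bounded away from zero outside any neighborhood of the critical points. So the usual arguments of Morse theory, which need only the gradient flow and the Morse lemma, apply there.

In case (1), take $R$ so large that $h<\beta$ on $\Omega$. Using $-h$, we see that the compact set $\Omega\cap\{h\geq\alpha\}$ has the homotopy type of a complex of dimension at most $N-q$. This set contains $\Omega\cap\{g\geq4\epsilon\}$, and hence any given compact subset of $\Omega$ if $\epsilon$ is small. This proves (1).

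In case (2), $\{h\leq\beta\}$ is obtained from $\{h\leq\alpha\}$, up to homotopy, by attaching cells of dimension at least $q$. A sphere of dimension at most $q-2$ in $W$ bounds a disc in $\R^N$, which lies in $\{h\leq\beta\}$ if $R$ is large. The sphere is therefore null-homotopic in $\{h\leq\alpha\}\subset\{\delta^2<8\epsilon\}$. For small $\epsilon$, Lemma~\ref{nbhd} shows that it is null-homotopic in $W$.
\end{proof}

\subsection{Complements}
Proposition~\ref{morse}(1) gives the required bound directly when $c$ divides $n$. We reduce to this case by taking a power.

\begin{proof}[Proof of Theorem~\ref{general}(2)]
Suppose first that $U$ is the interior of a polytope. Let $V'$ be the union of $V$ and the hyperplanes spanned by the facets of $U$, and let $W\subset(\R^n)^c$ be the union of the preimages of $V'$ under the $c$ projections. The $c$-fold product of $U\smallsetminus V$ is a union of bounded components of the complement of $W$. By Proposition~\ref{morse}(1), with $N=nc$ and $q=n$, it has no homology in degrees above $nc-n$. By the K\"unneth formula, $H_j(U\smallsetminus V;F)=0$ for every field $F$ and every $j>n-n/c$, that is, for $j\geq n-m$. The universal coefficient theorem gives the same vanishing over $\Z$.

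An arbitrary convex open set is an increasing union of interiors of polytopes, so this holds for all $U$. Finally, by duality,
\[
H^i_c(V\cap U)\cong H_{n-i}(U,U\smallsetminus V)\cong\widetilde H_{n-i-1}(U\smallsetminus V).\qedhere
\]
\end{proof}

\subsection{Links}

\begin{proof}[Proof of Theorem~\ref{general}(1)]
Replacing $V$ by a star, we may assume that it is the support of a simplicial fan $\Sigma$, with link $L$. Let $\ell$ be a linear function that is nonzero on every ray of $\Sigma$, let $H=\{\ell=1\}$, and let $W=V\cap H$. Then $W$ is homeomorphic to $L\cap\{\ell>0\}$. It is nonempty because $V$ is concave at $0$, and it is concave by Lemma~\ref{concave}(2). It has pure codimension $c$ in $H$.

We claim that $W$ is regular at infinity in $H$. Let $x_j\in H$ tend to infinity, with $\delta(x_j)$ converging to a positive number. After passing to a subsequence, $\dist(x_j,\sigma)$ either is bounded or tends to infinity, for each $\sigma\in\Sigma$. Let $\tau$ be the intersection of the cones of the first kind. By Hoffman's inequality $\dist(x_j,\tau)$ is bounded, so $\tau\neq0$. Since $\ell$ is not identically zero on $\tau$, there are points $z_j\in H\cap\operatorname{span}\tau$ with $|x_j-z_j|$ bounded.

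For large $j$, each $p\in P(x_j)$ lies in the relative interior of a cone of the first kind, and this cone contains $\tau$. So $W_p$ contains $\pm(p-z_j)$, and hence $\<x_j-p,p-z_j\>=0$. It follows that $\<a,x_j-z_j\>=\delta(x_j)^2$ for every $a\in D(x_j)$. This bounds $|a|$ away from zero, and proves the claim.

Since $\lfloor(n-1)/c\rfloor=m$, Proposition~\ref{morse}(2) shows that $L\cap\{\ell>0\}$ is $(m-2)$-connected. This space and $L_+=L\cap\{\ell\geq0\}$ both deformation retract onto the subcomplex spanned by the vertices where $\ell$ is positive. So $L_+$ is $(m-2)$-connected, as is $L_-=L\cap\{\ell\leq0\}$.

We now treat $L=L_+\cup L_-$, by induction on $d$. There is nothing to prove if $m=1$, so assume $m\geq2$, and hence $d\geq2$. By the van Kampen, Mayer--Vietoris, and Hurewicz theorems, it is enough to show that $L_0=L_+\cap L_-$ is $(m-3)$-connected. It is nonempty, because $W$ is unbounded by Lemma~\ref{concave}(1). This settles the case $m=2$.

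Suppose $m\geq3$, so $d\geq3$. The cone $V'=V\cap\{\ell=0\}$ has pure dimension $d-1$, and is concave away from the origin by Lemma~\ref{concave}(2). Let $\mu$ be a linear function that is nonpositive on $V'$. By concavity, its zero set in $L_0$ is open and closed. If $\mu$ were negative on a component of $L_0$, then the cone over that component would meet $\{\mu=-1\}$ in a bounded concave set of pure dimension $d-2>0$, contrary to Lemma~\ref{concave}. So $V'$ is concave at the origin as well. It has codimension $c$ in $\{\ell=0\}$, and $\lceil(d-1)/c\rceil\geq m-1$, so $L_0$ is $(m-3)$-connected by induction.
\end{proof}

\section{Proof of main result}

Let $X$ be as in Theorem~\ref{main}. It is defined over the algebraic closure of a finitely generated field, so by (a) we may assume that $K=\C$. Write $V=\Trop(X)$, let $L$ be its link, and let $j:X^\circ\hookrightarrow X$ be the smooth locus.

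Since $L$ is a neighborhood retract in the sphere, there are an open cone $O\subset\R^n\smallsetminus0$ containing $L$ and a retraction $\rho:O\to L$ that is invariant under scaling. For each $R$, all points of $V+B_R$ of sufficiently large norm lie in $O$.

\subsection{Fiber products}
Fix a field $F$ of coefficients. Let $\A_R=\A+B_R$, and consider the proper surjection
\[
\pi:X\times B_R\to\A_R,\qquad(x,b)\mapsto\Log x+b.
\]
Let $\K=Rj_*F$, and let $\mathcal P$ be the derived pushforward under $\pi$ of the pullback of $\K$ to $X\times B_R$. This is a bounded complex of sheaves on $\A_R$, with no cohomology in negative degrees, and the natural map from the constant sheaf $F$ to $\mathcal H^0(\mathcal P)$ is injective.

\begin{proposition}\label{vanishing}
Let $k\geq1$. If $R$ is sufficiently large then
\[
H^i_c(\A_R,\mathcal P^{\otimes k})=0\quad\text{for } i<\max(1,\,n-kc).
\]
\end{proposition}

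\begin{proof}
For $x=(x_1,\ldots,x_k)\in X^k$, put $\psi(x)=\max_{r,s}\|\Log x_r-\Log x_s\|_\infty$. The $k$-fold fiber product of $X\times B_R$ over $\A_R$ projects properly onto $Z=\{\psi\leq2R\}\subset X^k$, with convex fibers. The K\"unneth formula for proper maps therefore gives
\[
H^i_c(\A_R,\mathcal P^{\otimes k})\cong H^i_c(Z,\K^{\boxtimes k}).
\]
Now $Z$ is the preimage of a compact set $S\subset T^{k-1}$ under the affine morphism
\[
f:X^k\to T^{k-1},\qquad x\mapsto(x_2/x_1,\ldots,x_k/x_1).
\]
By base change, the group above is $H^i(S,Rf_!\K^{\boxtimes k})$.

We use the following properties of the middle perverse $t$-structure \cite{BBD}. Derived direct image under an open immersion is left exact, exterior product is exact, and $Rf_!$ is left exact when $f$ is affine, which is Artin's theorem. Moreover, an object of ${}^pD^{\geq a}$ on a variety of dimension $b$ has no cohomology sheaves in degrees below $a-b$. It follows that $\K\in{}^pD^{\geq d}$, that $Rf_!\K^{\boxtimes k}\in{}^pD^{\geq kd}$, and that the latter complex has no cohomology sheaves in degrees below
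\[
kd-(k-1)n=n-kc.
\]
This gives the vanishing for $i<n-kc$, for every $R$.

It remains to treat $i=0$, and here we use irreducibility. The sheaf $\mathcal H^0(\K)$ is the pushforward of the constant sheaf on the normalization $\widetilde X$. So $H^0_c(Z,\K^{\boxtimes k})$ is the space of compactly supported locally constant functions on $\widetilde Z=\{\psi\leq2R\}\subset\widetilde X^k$. We must show that $\widetilde Z$ has no nonempty compact open subset.

The function $e^\psi$ is continuous and semialgebraic, so $\psi$ takes only finitely many values at its local minima on $\widetilde X^k$. Let $b$ be the largest. The set $\{\psi\leq b\}$ has finitely many connected components, and each can be joined to the diagonal by a path in the connected space $\widetilde X^k$. So, for large $R$, all local minima of $\psi$ lie in the component of $\widetilde Z$ that contains the diagonal. A nonempty compact open subset of $\widetilde Z$ contains a local minimum of $\psi$, and therefore contains this whole component. This is impossible, since the diagonal is closed and not compact.
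\end{proof}

\subsection{Homology}
We pass from $\mathcal P$ to the constant sheaf by a standard form of cohomological descent. Put
\[
e=\left\lceil\frac{n-1}{c}\right\rceil=\left\lfloor\frac{d-2}{c}\right\rfloor+2.
\]

\begin{proposition}\label{homology}
$\widetilde H_i(L;\Z)=0$ for $i\leq e-2$.
\end{proposition}

\begin{proof}
Choose $R$ so that $V\subset\A_R$ and Proposition~\ref{vanishing} holds for all $k\leq e$. If $k<e$ then $n-kc\geq(e-1-k)c+2\geq e-k+1$. Hence
\begin{equation}\label{base}
H^i_c(\mathcal P^{\otimes k})=0\quad\text{for } 1\leq k\leq e \text{ and } i\leq e-k,
\end{equation}
where cohomology is taken on $\A_R$. Complete $F\to\mathcal P$ to a distinguished triangle $\mathcal I\to F\to\mathcal P$. The cohomology sheaves of $\mathcal I$ lie in positive degrees, so those of $\mathcal I^{\otimes e}$ lie in degrees at least $e$.

We claim that $H^i_c(\mathcal P^{\otimes k}\otimes\mathcal I^{\otimes l})=0$ whenever $k\geq1$, $k+l\leq e$, and $i\leq e-k$. For $l=0$ this is \eqref{base}. The claim follows by induction on $l$ from the exact sequence
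\[
H^{i-1}_c(\mathcal P^{\otimes (k+1)}\otimes\mathcal I^{\otimes l})\to H^i_c(\mathcal P^{\otimes k}\otimes\mathcal I^{\otimes (l+1)})\to H^i_c(\mathcal P^{\otimes k}\otimes\mathcal I^{\otimes l}).
\]
Let $i<e$. The case $k=1$ shows that all of the maps
\[
0=H^i_c(\mathcal I^{\otimes e})\to\cdots\to H^i_c(\mathcal I)\to H^i_c(\A_R;F)
\]
are surjective. So $H^i_c(\A_R;F)=0$.

By Lemma~\ref{amoeba}, there is a $C$ such that $O$ contains every point of $\A_R$ of norm at least $C$. Send such a point $w$ to $(|w|-C)\rho(w)$, and send the rest of $\A_R$ to $0$. This is a proper map $\A_R\to V$ whose restriction to $V$ is properly homotopic to the identity. So $H^i_c(V;F)=\widetilde H^{i-1}(L;F)$ is a direct summand of $H^i_c(\A_R;F)$, and vanishes for $i<e$. Since $F$ is arbitrary and $L$ is a finite complex, the proposition follows.
\end{proof}

\subsection{The fundamental group}
We adapt the diagonal argument of Fulton and Hansen \cite{FH}, using the following case of a theorem of Goresky and MacPherson \cite[Part~II, Section~1.2]{GM}, in which the linear subspace is the hyperplane at infinity.

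\begin{LT}
If $Y\subset\C^M$ is a smooth connected locally closed subvariety of dimension $r$, then the pair $(Y,Y\cap\{|y|>b\})$ is $(r-1)$-connected for all large $b$.
\end{LT}

\noindent We apply this to locally closed subvarieties of $T$, embedded in $\C^{2n}$ by $x\mapsto(x,x^{-1})$. Each set $\{|y|>b\}$ in $T$ then contains a set of the form $\{|\Log x|>C\}$, and conversely.

\begin{proposition}\label{pi1}
If $d\geq c+2$ then $L$ is simply connected.
\end{proposition}

\begin{proof}
By Proposition~\ref{homology}, $L$ is connected. Let $\Gamma=\pi_1(L)$, and let $\mathcal E$ be the $\Gamma$-torsor on $O$ obtained by pulling back the universal cover of $L$ under $\rho$. Then $\Log^*\mathcal E$ is defined on the part of $X^\circ$ where $|\Log x|$ is large. Since $d\geq3$, the Lefschetz Theorem provides a $\Gamma$-torsor $\mathcal Q$ on $X^\circ$ that agrees with $\Log^*\mathcal E$ where $|\Log x|>C_0$, for some $C_0$.

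Let $\mathcal J$ be the covering space of $X^\circ\times X^\circ$ whose fiber over $(x_1,x_2)$ is the set of isomorphisms of torsors $\mathcal Q_{x_1}\to\mathcal Q_{x_2}$. For each $R>0$, choose $C(R)>C_0+R$ such that $O$ contains the ball of radius $R$ about any point of $\A$ of norm greater than $C(R)$. Let $G\subset X^\circ\times X^\circ$ be the open set of pairs satisfying
\[
|\Log x_1-\Log x_2|<R\quad\text{and}\quad|\Log x_1|>C(R),\quad\text{for some } R.
\]
Transport in $\mathcal E$ along the segment from $\Log x_1$ to $\Log x_2$ defines a section $s$ of $\mathcal J$ over $G$. We claim that $s$ extends to $X^\circ\times X^\circ$.

Let $f:X^\circ\times X^\circ\to T$ take $(x_1,x_2)$ to $x_2/x_1$. There is a smooth dense Zariski open subset $S$ of the closure of the image of $f$ over which $f$ is smooth and topologically locally trivial \cite[Corollaire~5.1]{Verdier}. Let $Y$ be a connected component of a fiber over $S$. The first projection embeds $Y$ in $T$, and $\dim Y\geq2d-n\geq2$. Since $\Log x_1-\Log x_2$ is constant on $Y$, we have $Y\cap G=Y\cap\{|\Log x_1|>C\}$ for some $C$. By the Lefschetz Theorem, there is a unique section $s_Y$ of $\mathcal J$ over $Y$ that agrees with $s$ wherever $|\Log x_1|$ is sufficiently large.

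In fact $s_Y=s$ on all of $Y\cap G$, because $|\Log x_1|$ is unbounded on each component of $Y\cap G$. To see this, pass to the normalization of the closure of $Y$ in $T$. There $|\Log x_1|^2$ is a proper unbounded plurisubharmonic function, so by the maximum principle it is unbounded on every component of $\{|\Log x_1|>C\}$. Each such component is normal, and so meets the Zariski open set $Y$ in a dense connected subset.

The sections $s_Y$ vary continuously. Indeed, over a small ball in $S$ on which $f$ is trivial, $s_Y$ extends to a section $s'$ over the product of $Y$ with the ball. It agrees with $s$ at a point of $Y\cap G$, and hence on a neighborhood of that point. This neighborhood meets every sufficiently close component $Y'$ in the product, so $s'$ restricts to $s_{Y'}$. We obtain a section of $\mathcal J$ over $f^{-1}(S)$. The complement of $f^{-1}(S)$ is a proper subvariety of the connected manifold $X^\circ\times X^\circ$, so the section extends across it. By density, the extension agrees with $s$ on $G$. This proves the claim, and we write $s$ for the extension.

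Fix $x_0\in X^\circ$ and $q_0\in\mathcal Q_{x_0}$. Then $\sigma(x)=s(x_0,x)q_0$ is a section of $\mathcal Q$. The identity
\begin{equation}\label{cocycle}
s(x_1,x_2)\,\sigma(x_1)=\sigma(x_2)
\end{equation}
holds at the diagonal points of $G$, and hence everywhere, by connectedness. By Lemma~\ref{amoeba}, there is an $R$ such that for every $w\in V$ some $x\in X^\circ$ satisfies $|\Log x-w|<R/2$. If $|w|>C(R)+R$, transport $\sigma(x)$ along the segment from $\Log x$ to $w$. The result is independent of $x$ by \eqref{cocycle}, since for two choices $x_1$ and $x_2$ the triangle with vertices $\Log x_1$, $\Log x_2$, and $w$ lies in $O$. It is continuous in $w$, since the same $x$ serves for all nearby points. Thus $\mathcal E$ has a section over a large dilate of $L$, and $\Gamma$ is trivial.
\end{proof}

\subsection{Conclusion of proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $d\leq c+1$, the assertion is that $L$ is connected, which follows from Proposition~\ref{homology}. Otherwise $L$ is simply connected by Proposition~\ref{pi1}, and its reduced homology vanishes through degree $\lfloor(d-2)/c\rfloor$ by Proposition~\ref{homology}. The Hurewicz theorem completes the proof.
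\end{proof}

\section{Appendix: Optimality of the bounds}

Let $N>c\geq1$ and $k=\lceil N/c\rceil$. Let $I_1,\ldots,I_{k-1}$ be the first $k-1$ consecutive blocks of $c$ elements of $\{1,\ldots,N\}$, and let $I_k$ consist of the last $c$ elements. These sets cover $\{1,\ldots,N\}$, and each $I_i$ has an element $a_i$ that lies in none of the others. Let
\[
A=\bigcup_{i=1}^k\{x\in\R^N \mid x_b=0\text{ for all } b\in I_i\},
\]
and let $\Theta\cong\R^{k-1}$ be the boundary of the orthant $\R^k_{\geq0}$. The map
\[
\theta:A\to\Theta,\qquad\theta(x)_i=\sum_{b\in I_i}|x_b|,
\]
is proper and homogeneous, and has the section $y\mapsto\sum y_ie_{a_i}$.

\begin{example}
Take $N=n=c+d$, so $k-1=\lceil d/c\rceil=m$. Then $A$ is the tropicalization of a union of $d$-dimensional subtori. Its link retracts onto a sphere of dimension $m-1$, and $H_{n-m-1}(\R^n\smallsetminus A)$ and $H^m_c(A)$ are nonzero. So Theorem~\ref{general} is optimal.
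\end{example}

For irreducible examples we use a monomial image of a product of linear spaces, in the manner of tropical implicitization \cite{SY}.

\begin{proposition}
For every $d\geq2$ and $c\geq1$, there is an irreducible $X$ of dimension $d$ and codimension $c$ such that the link of $\Trop(X)$ has nonzero homology in degree $\lfloor(d-2)/c\rfloor+1$.
\end{proposition}

\begin{proof}
Take $N=c+d-1$, so $k=\lfloor(d-2)/c\rfloor+2\leq d$. Let $\Lambda\subset\mathbb G_m^N$ be a general affine linear subspace of dimension $d-1$. Then $\Trop(\Lambda)$ is the fan whose maximal cones are spanned by any $d-1$ of the vectors $e_1,\ldots,e_N,-\sum e_b$. Put
\[
v_i=-\sum_{b\notin I_i}e_b\in\R^N\quad\text{and}\quad u=-\sum_{i=1}^k(v_i,1)\in\R^{N+1}.
\]
Let $\Lambda'\subset\mathbb G_m^k$ be a general line. Let $X\subset\mathbb G_m^{N+1}$ be the closure of the image of $\Lambda\times\Lambda'$ under the homomorphism that includes $\mathbb G_m^N$ as the first $N$ factors and takes the $i$th factor of $\mathbb G_m^k$ to the one parameter subgroup $(v_i,1)$. Then $X$ is irreducible. By (c), $\Trop(X)$ is the sum of $\Trop(\Lambda)\times 0$ and the union of the rays through $(v_1,1),\ldots,(v_k,1),u$. In particular, $X$ has dimension $d$.

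The part of the link $L$ where the last coordinate is positive is homeomorphic to the slice at height one,
\[
W=\bigcup_{i=1}^k\big(v_i+\Trop(\Lambda)\big).
\]
The origin is in the relative interior of the maximal face $v_i+\sum_{b\notin I_i}\R_{\geq0}e_b$ of the $i$th translate. So $W$ agrees with $A$ near the origin. For small $\epsilon$, we therefore get a continuous map
\[
L\to\Theta/\{\textstyle\sum y_i\geq\epsilon\}\cong S^{k-1},
\]
given by $\theta$ near the origin of $W$ and constant elsewhere.

The same maximal face contains the cone spanned by the $e_{a_l}$ with $l\neq i$. So $\Trop(X)$ contains the cone spanned by these $k-1$ vectors and $e_{N+1}$. It also contains the cone spanned by these vectors and $u$, since $k-1\leq d-1$. The links of these $2k$ cones form the suspension of the boundary of a $(k-1)$-simplex. This sphere in $L$ maps to $S^{k-1}$ with degree $\pm1$, so $H_{k-1}(L;\Z)\neq0$.
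\end{proof}

\end{document}
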